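# The Kazhdan–Lusztig formula for arbitrary Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the characters of all simple highest weight modules of positive level over an arbitrary Kac–Moody algebra, with no symmetrizability hypothesis. The highest weight may be singular, nonintegral or nonreal. The answer is the Kazhdan–Lusztig formula for the integral Weyl group, and it holds layer by layer in the Jantzen filtration. Without a Casimir operator, Verma modules can become reducible along curved hypersurfaces. The main step is to show that, over the interior of the Tits cone, only the hyperplanes attached to real roots occur.

**Keywords:** Kazhdan–Lusztig conjecture, Jantzen filtration, non-symmetrizable Kac–Moody algebra, highest weight module

## 1. Introduction

A basic problem about a Lie algebra with a triangular decomposition is to compute the characters of its simple highest weight modules $L(\lambda)$. This amounts to finding their multiplicities in the Verma modules $M(\lambda)$. For a semisimple Lie algebra with Weyl group $W$ and a dominant integral weight $\lambda$, Kazhdan and Lusztig [KL] conjectured that

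$$[M(x\cdot\lambda):L(y\cdot\lambda)]=P_{x,y}(1),\qquad x,y\in W. \tag{1.1}$$

This was proved by Beilinson–Bernstein and Brylinski–Kashiwara [BB1, BK]. The individual coefficients of $P_{x,y}$ give the multiplicities in the layers of the Jantzen filtration [BB2].

Deodhar, Gabber and Kac [DGK] extended the conjecture to symmetrizable Kac–Moody algebras. There it is a theorem of Kashiwara, Kashiwara–Tanisaki and Casian [Kas, KT1, Ca]. Nonintegral and singular weights were treated by Kashiwara–Tanisaki [KT2, KT3] and Fiebig [F1, F2].

Both sides of (1.1) make sense for every generalized Cartan matrix, and so does the geometry of Schubert varieties. All of these proofs, however, rely on knowing which simple modules can occur in a Verma module. In infinite type this is the theorem of Kac and Kazhdan [KK], whose proof uses the Casimir operator and hence symmetrizability.

Much less is known without that hypothesis. Kumar and Mathieu computed the character of the maximal integrable quotient of a Verma module [Ku, M1]. Dhillon and Khare [DK] found the set of weights of every $L(\lambda)$, and pointed out that the multiplicities were beyond the available methods. Some facts about Shapovalov determinants that do not need symmetrizability are collected by Gorelik [Go].

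In this paper we prove (1.1) for every Kac–Moody algebra, together with its nonintegral and singular versions and its refinement by the Jantzen filtration. Section 2 states these formulae. Section 3 states the substitute for the Kac–Kazhdan theorem on which they rest, and shows that the usual linear criterion for reducibility fails in general. The proofs occupy Sections 4–6.

## 2. Three formulae for Verma modules and simple modules

We begin with notation. Let $A=(a_{ij})_{i,j\in I}$ be any generalized Cartan matrix, and let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ be its Kac–Moody algebra as defined in [Kac]. Thus $\mathfrak g$ is generated by $\mathfrak h$ and the $e_i,f_i$, with $[e_i,f_i]=h_i$ and $\alpha_j(h_i)=a_{ij}$, and no nonzero ideal meets $\mathfrak h$ trivially. The algebra defined by the Serre relations has the same simple highest weight modules.

Put $Q^+=\sum_i\mathbb Z^{\geqslant0}\alpha_i$, and write $\mu\leqslant\lambda$ if $\lambda-\mu\in Q^+$. Fix a real form $\mathfrak h_{\mathbb R}$ of the realization, so that weights have real parts. Fix a real weight $\rho$ with all $\rho(h_i)=1$, and set $w\cdot\lambda=w(\lambda+\rho)-\rho$.

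Let $C\subset\mathfrak h^*_{\mathbb R}$ be the open dominant chamber, and let $X$ be the interior of the Tits cone $W\overline C$. It is a convex cone, consisting of the points of $W\overline C$ with finite stabilizer [Kac, Proposition 3.12]. We say that $\lambda\in\mathfrak h^*$ has *positive level* if
$$\operatorname{Re}(\lambda+\rho)\in X.$$
In finite type this is no restriction. In affine type it says that the real part of the level exceeds the critical level.

We use the standard properties of integral root systems; see [MP, Chapter 5], and compare [KT2, §2.2]. Let $\Delta_\lambda$ be the set of real roots $\alpha$ with $\lambda(\alpha^\vee)\in\mathbb Z$. Its positive roots have a base, possibly infinite or linearly dependent, whose Cartan integers form a generalized Cartan matrix. The group $W_\lambda=\langle s_\alpha:\alpha\in\Delta_\lambda\rangle$ is the corresponding Coxeter group. The length $\ell$, the Bruhat order and the polynomials $P_{x,y}$ below are those of $W_\lambda$.

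Call $\lambda$ *dominant* if $(\lambda+\rho)(\alpha^\vee)\geqslant0$ for all positive $\alpha\in\Delta_\lambda$. Its stabilizer $W_0\subset W_\lambda$ is then a standard parabolic subgroup. When $W_0$ is finite, let $W_\lambda^{\max}$ be the set of longest representatives of the cosets in $W_\lambda/W_0$.

Every weight of positive level equals $y\cdot\lambda$ for a dominant $\lambda$ of positive level and some $y\in W_\lambda^{\max}$. The following theorems therefore cover all such weights. **In each of them, $\mathfrak g$ is arbitrary and $\lambda$ is dominant of positive level.**

**Theorem 2.1 (Kazhdan–Lusztig formula).** *Let $x\in W_\lambda$. Every simple subquotient of $M(x\cdot\lambda)$ is of the form $L(y\cdot\lambda)$ with $y\in W_\lambda^{\max}$, and*
$$[M(x\cdot\lambda):L(y\cdot\lambda)]=P_{x,y}(1).$$

The second formula gives every weight multiplicity from the Cartan matrix and the highest weight alone. Define the inverse polynomials by $\sum_{z}(-1)^{\ell(z)-\ell(y)}Q_{y,z}P_{z,w}=\delta_{y,w}$.

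**Theorem 2.2.** *For $y\in W_\lambda^{\max}$,*
$$\operatorname{ch}L(y\cdot\lambda)=\frac{\sum_{z\in W_\lambda,\ z\geqslant y}(-1)^{\ell(z)-\ell(y)}Q_{y,z}(1)\,e^{z\cdot\lambda}}{\sum_{w\in W}\det(w)\,e^{w\cdot0}}.$$

The third formula is the multiplicity form of Jantzen's conjecture. Let $M(\nu)=M(\nu)^0\supset M(\nu)^1\supset\cdots$ be the Jantzen filtration in the direction $\rho$.

**Theorem 2.3.** *For $x,y\in W_\lambda^{\max}$,*
$$\sum_{k\geqslant0}\big[M(x\cdot\lambda)^k/M(x\cdot\lambda)^{k+1}:L(y\cdot\lambda)\big]\,q^{(\ell(y)-\ell(x)-k)/2}=P_{x,y}(q).$$

For regular integral $\lambda$ and $y=1$, Theorem 2.2 is the Weyl–Kac formula; our concern is with the nonintegrable modules. For symmetrizable $\mathfrak g$, Theorems 2.1 and 2.2 follow from the work cited in the introduction. To our knowledge, no Kazhdan–Lusztig formula was previously available for a non-symmetrizable algebra.

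## 3. Linkage without a Casimir operator

For $0\neq\beta\in Q^+$, set
$$Z_\beta=\{\lambda\in\mathfrak h^*:\operatorname{Hom}(M(\lambda-\beta),M(\lambda))\neq0\}.$$
This set is Zariski closed, being cut out by the maximal minors of the map $(e_i)_{i\in I}$ on $M(\lambda)_{\lambda-\beta}$.

A *wall* is a pair $(\beta,Z)$, where $Z$ is an irreducible hypersurface of $\mathfrak h^*$ contained in $Z_\beta$. Call it *imaginary* if $W\beta\subset Q^+$. Call it *real* if, for a positive real root $\alpha$ and an integer $n>0$,
$$\beta=n\alpha,\qquad Z=\{\lambda:(\lambda+\rho)(\alpha^\vee)=n\}.$$

**Proposition 3.1.** *Every wall is real or imaginary. The group $W$ permutes the imaginary walls by $(\beta,Z)\mapsto(w\beta,w\cdot Z)$.*

Call a weight *critical* if it lies on an imaginary wall. For symmetrizable $\mathfrak g$, by [KK], this means that $2(\lambda+\rho,\beta)=(\beta,\beta)$ for some positive imaginary root $\beta$. In that case the next statement follows by comparing signs. In general we have no equations for the imaginary walls, and it is the main step of the paper.

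**Theorem 3.2.** *No weight of positive level is critical.*

Let $\preceq$ be the partial order generated by the relations $s_\alpha\cdot\nu\prec\nu$, where $\alpha$ is a positive real root and $(\nu+\rho)(\alpha^\vee)\in\mathbb Z^{>0}$. We call such a pair of weights an *edge*, with *label* $\alpha^\vee$.

**Theorem 3.3 (Strong linkage).** *If $\lambda$ is noncritical and $[M(\lambda):L(\mu)]\neq0$, then $\mu\preceq\lambda$.*

**Theorem 3.4.** *The conclusions of Theorems 2.1, 2.2 and 2.3 hold for every noncritical dominant $\lambda$ with $W_0$ finite.*

The results of Section 2 follow from Theorems 3.2 and 3.4. We do not compute characters at critical weights. The following example shows that they behave differently from the symmetrizable case.

### A curved wall

Let $I=\{1,2,3\}$, with all $a_{ij}\neq0$ and $a_{12}a_{23}a_{31}\neq a_{21}a_{32}a_{13}$. For distinct nonzero $t_1,t_2,t_3$, take the weight function of Schechtman and Varchenko [SV],
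$$u=\sum_{(i,j,k)}\frac{f_if_jf_k}{(t_i-t_j)(t_j-t_k)t_k},$$
summed over the orderings of $I$. Its coefficients add up to $1/(t_1t_2t_3)$, so $u\neq0$. Partial fractions give
$$e_1uv_\lambda=\Big(\frac{\lambda(h_1)}{t_1}-\frac{a_{12}}{t_1-t_2}-\frac{a_{13}}{t_1-t_3}\Big)\Big(\frac{f_2f_3}{(t_2-t_3)t_3}+\frac{f_3f_2}{(t_3-t_2)t_2}\Big)v_\lambda,$$
and similarly for $e_2,e_3$. Hence $uv_\lambda$ is singular when $\lambda(h_i)=\sum_{j\neq i}a_{ij}t_i/(t_i-t_j)$ for all $i$.

The numbers $p_i=t_i/(t_i-t_{i+1})$, with indices modulo 3, sweep out a dense subset of the smooth quadric $p_1p_2p_3=(p_1-1)(p_2-1)(p_3-1)$. The affine map $(p_i)\mapsto(\lambda(h_i))$ has determinant $a_{12}a_{23}a_{31}-a_{21}a_{32}a_{13}\neq0$. Thus $Z_{\alpha_1+\alpha_2+\alpha_3}$ contains an irreducible quadric hypersurface.

## 4. Ingredients of the proofs

### Positivity

Let $*$ be the antilinear anti-involution of $\mathfrak g$ that fixes $\mathfrak h_{\mathbb R}$ and exchanges $e_i$ and $f_i$.

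**Proposition 4.1.** *Let $\gamma$ be a positive root and $0\neq f\in\mathfrak g_{-\gamma}$. Then $[f^*,f]=\sum_{i\in\operatorname{supp}\gamma}c_ih_i$ with all $c_i>0$.*

We unfold $A$ along a tree. Infinite unfoldings have been used for non-symmetrizable exchange matrices by Huang and Li [HL].

*Proof.* We may assume $A$ indecomposable. There is a tree $\mathsf T$, with vertices coloured by $I$, in which each vertex of colour $k$ has exactly $-a_{jk}$ neighbours of colour $j\neq k$ and none of colour $k$. One builds it outwards from a vertex, using $a_{jk}=0\Leftrightarrow a_{kj}=0$. The same construction shows that its colour-preserving automorphisms are transitive on each colour.

Let $\mathfrak s$ be the union of the derived simply laced Kac–Moody algebras of the finite subtrees. For a vertex $o$, let $V_o$ be the union of their fundamental modules at $o$, with highest weight vector $v_o$. By [Kac, Theorems 2.2 and 11.7], $V_o$ is unitary. By the same results, for $z\in\mathfrak s_{-\delta}$ with $\delta=\sum_p\delta_p\alpha_p>0$, we have $[z^*,z]=\|z\|^2\sum_p\delta_ph_p$ for a norm $\|\cdot\|$. Normalize $\|v_o\|=1$.

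Since $\mathsf T$ is locally finite, each vector of $V_o$ is killed by almost all $e_p$ and $h_p$. By integrability it is killed by almost all $f_p$. So the sums $E_j,F_j,H_j$ of these operators over the vertices of colour $j$ act on $V_o$. By the definition of $\mathsf T$, they satisfy the Chevalley relations for $A$. They therefore define an action of the Lie algebra $\tilde{\mathfrak g}$ generated by the $e_j,f_j,h_j$ with only those relations.

Lift $f$ to $\phi\in\tilde{\mathfrak g}$ of degree $-\gamma$, and write $[\phi^*,\phi]=\sum_{i\in\operatorname{supp}\gamma}c_ih_i$. Substituting the $F_j$ and expanding writes $\phi$ as a formal sum of elements $\phi_\delta\in\mathfrak s_{-\delta}$, where $\delta$ runs over the roots lying above $\gamma$. Colour-preserving automorphisms permute the $\phi_\delta$. If $o$ has colour $i$, then
$$c_i=\|\phi v_o\|^2=\sum_\delta\delta_o\|\phi_\delta\|^2\geqslant0.$$

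Suppose $c_i=0$ for some $i\in\operatorname{supp}\gamma$. Every $\delta$ above $\gamma$ involves a vertex of colour $i$, so all $\phi_\delta$ vanish. Thus $\phi$ kills $\bigoplus_oV_o$. The span of the $h_j$ acts faithfully on this module, so it meets the ideal generated by $\phi$ trivially. Hence $f=0$ in $\mathfrak g$, a contradiction. ∎

The usual lifts of the simple reflections to automorphisms of $\mathfrak g$ commute with $*$. So for $w\in W$:

**(4.2)** The element $w[f^*,f]$ is a combination of the $h_i$, $i\in\operatorname{supp}w\gamma$, whose coefficients are nonzero and have the sign of $w\gamma$.

### A trace identity

The next lemma is a form of the known fact that $2\rho$ is a semi-infinite character; compare [S1].

**Lemma 4.3.** *Let $f\in\mathfrak g_{-\gamma}$ with $\gamma>0$, and put $t_\delta=\operatorname{tr}(\operatorname{ad}f\operatorname{ad}f^*\mid\mathfrak g_{-\delta})$. Then $t_{\gamma-\delta}=\overline{t_\delta}$, and*
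$$\sum_{0<\delta<\gamma}t_\delta=(2\rho-\gamma)([f^*,f]).$$

*Proof.* By cyclicity, $t_\delta$ is the trace of $\operatorname{ad}f^*\operatorname{ad}f$ on $\mathfrak g_{\gamma-\delta}$. Applying $*$ gives the first claim.

Let $\pi:\mathfrak g\to\mathfrak n^-$ be the projection, and let $T_a=\pi\circ\operatorname{ad}a$ act on $\mathfrak n^-$. The operator $\kappa(a,b)=[T_a,T_b]-T_{[a,b]}$ has finite rank. The Jacobi identity gives
$$\sum_{\rm cyclic}\kappa([a,b],c)=-\sum_{\rm cyclic}[\kappa(a,b),T_c].$$
Therefore $\operatorname{tr}\kappa(a,b)-2\rho([a,b])$ is a 2-cocycle of weight zero, where $\rho$ is extended by zero on root spaces.

This cocycle vanishes on $\mathfrak h\times\mathfrak g$ and on the pairs $(e_i,f_i)$. Its kernel is thus a subalgebra containing the generators, so the cocycle is zero. Finally, $\operatorname{tr}\kappa(f^*,f)=\sum_{0<\delta\leqslant\gamma}t_\delta$ and $t_\gamma=\gamma([f^*,f])$. ∎

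### Reflecting singular vectors

Let $\psi:U(\mathfrak n^-)\to\mathbb C$ be the character with $\psi(f_i)=1$ for all $i$. For a commutative $\mathbb C$-algebra $B$ and $\lambda\in\mathfrak h^*\otimes B$, put
$$\operatorname{Sing}_\beta(\lambda)=\{u\in U(\mathfrak n^-)_{-\beta}\otimes B:\mathfrak n^+uv_\lambda=0\}.$$
We use complex powers of $f_i$, following [MFF, KT2, M2].

**Lemma 4.4.** *Let $\mu=\lambda-\beta$, $a=(\lambda+\rho)(h_i)$ and $b=(\mu+\rho)(h_i)$.*

1. *If $a+k$ is invertible for all $k\in\mathbb Z$, there is a $B$-linear isomorphism $\operatorname{Sing}_\beta(\lambda)\cong\operatorname{Sing}_{s_i\beta}(s_i\cdot\lambda)$ preserving $\psi$.*
2. *If $B=\mathbb C$ and $b\in\mathbb Z^{<0}$, then $\operatorname{Sing}_\beta(\lambda)$ embeds, preserving $\psi$, in the space of singular vectors of weight $s_i\cdot\mu$ in one of $M(\lambda)$, $M(s_i\cdot\lambda)$.*

*Proof.* Write $e,f$ for $e_i,f_i$. Since $\operatorname{ad}f$ is locally nilpotent, we may invert $f$ in $U(\mathfrak g)$. For $c\in B$ define
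$$\Phi_c(z)=\sum_{k\geqslant0}\binom ck(\operatorname{ad}f)^k(z)f^{-k}.$$
For integral $c$ this is conjugation by $f^c$. By polynomiality, the $\Phi_c$ are automorphisms with $\Phi_c\Phi_d=\Phi_{c+d}$. They preserve $U(\mathfrak n^-)[f^{-1}]\otimes B$ and $\psi$, and they fix $e_j$ for $j\neq i$. Moreover,
$$\Phi_c(h)=h+c\,\alpha_i(h),\qquad\Phi_c(e)=e-cf^{-1}(h_i+c+1).$$

(1) Let $M=M(s_i\cdot\lambda)$, with generator $v$. These formulae show that $v$ is a highest weight vector of weight $\lambda$ for the action on $M[f^{-1}]$ twisted by $\Phi_a$. Given $u\in\operatorname{Sing}_\beta(\lambda)$, set $u'=f^{b-a}\Phi_a(u)$. Then $u'v$ has weight $s_i\cdot\mu$ and is killed by every $\Phi_b(e_j)$. It is also killed by $h_i+b+1$, so it is singular.

Its image $m$ in $M[f^{-1}]/M$ satisfies $f^km=0$ for some $k$. Hence
$$0=e^kf^km=k!\prod_{j=1}^k(-b-j)\,m,$$
so $m=0$ and $u'v\in M$. The same construction in the other direction inverts $u\mapsto u'$.

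(2) Here $a$ is an integer. If $a<0$, embed $M(\lambda)$ in $M(s_i\cdot\lambda)$ using $f^{-a}$. We may thus assume $a\geqslant0$. Put $M=M(\lambda)$. For $u\in\operatorname{Sing}_\beta(\lambda)$, the vector $f^buv_\lambda\in M[f^{-1}]$ is singular of weight $s_i\cdot\mu$. It suffices to show that $e$ is injective on $M[f^{-1}]/M$.

Let $\mathfrak u$ be the sum of the negative root spaces other than $\mathbb Cf$. As an $\mathfrak{sl}_2$-module, $M[f^{-1}]/M\cong U(\mathfrak u)\otimes N$, where $N$ has basis $f^{-k}v_\lambda$ for $k\geqslant1$. We have $ef^{-k}v_\lambda=-k(a+k)f^{-k-1}v_\lambda$, so $e$ is injective on $N$. It is locally nilpotent on $U(\mathfrak u)$, and hence injective on the tensor product. ∎

### Walls at infinity

The following is a variant of the leading term calculation in [KK].

**Lemma 4.5.** *Let $\zeta=\lim t_k\lambda_k$, where $\lambda_k\in Z_\beta$ and $t_k\to0$ in $\mathbb C$. Suppose $w\operatorname{Re}\zeta\in\overline C$, and put $J=\{j:(w\operatorname{Re}\zeta)(h_j)=0\}$. Then $w\beta$ is supported on $J$.*

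*Proof.* For $e\in\mathfrak n^+$, the action of $e$ on $M(\lambda)\cong U(\mathfrak n^-)$ is affine-linear in $\lambda$. Its linear part $\partial_{e,\lambda}$ lowers the PBW filtration by one. On $S(\mathfrak n^-)$ it induces the derivation $f\mapsto\lambda([e,f])$.

Choose unit vectors in $\operatorname{Sing}_\beta(\lambda_k)$ and pass to a convergent subsequence. The limit $u\neq0$ is killed by every $\partial_{e,\zeta}$. Its symbol therefore lies in $S(\mathfrak r)$, where
$$\mathfrak r=\{f\in\mathfrak n^-:\zeta([\mathfrak n^+,f])=0\}.$$
If $0\neq f\in\mathfrak r_{-\gamma}$, then $\operatorname{Re}\zeta([f^*,f])=0$. By (4.2), $w\gamma$ is supported on $J$. Since $\beta$ is a sum of such roots $\gamma$, the lemma follows. ∎

**Corollary 4.6.**

1. *$Z_\beta\neq\mathfrak h^*$.*
2. *If $Z_\beta$ contains a hyperplane $\lambda(h_i)=c$, then $\beta\in\mathbb Z\alpha_i$.*
3. *If $(\beta,\{p=0\})$ is an imaginary wall, the top homogeneous part $p_{\rm top}$ has no zero $\zeta$ with $\operatorname{Re}\zeta\in X$. In particular, no translate of an imaginary wall is a real wall.*

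*Proof.* For (1), take $\zeta=\rho$. For (2), take $\zeta\in\overline C$ with $J=\{i\}$.

For (3), every zero of $p_{\rm top}$ is a limit as in Lemma 4.5, because $p_{\rm top}$ cuts out the points at infinity of the hypersurface. If $\operatorname{Re}\zeta\in X$, then $W_J$ is finite. The $W_J$-orbit of $w\beta$ then sums to zero, contrary to $W\beta\subset Q^+\setminus\{0\}$. The last claim holds because every real coroot vanishes somewhere on $X$. ∎

## 5. The location of the walls

*Proof of Proposition 3.1.* Let $(\beta,Z)$ be a wall with $\beta\notin\mathbb Z\alpha_i$. By Corollary 4.6(2), $\lambda(h_i)$ is nonconstant on $Z$, hence nonintegral on a Zariski dense subset. By Lemma 4.4(1), $(s_i\beta,s_i\cdot Z)$ is again a wall; in particular $s_i\beta\in Q^+$. This proves the second claim.

If $W\beta\not\subset Q^+$, a sequence of such reflections must reach a wall of degree $n\alpha_i$. Since $Z_{n\alpha_i}$ is the hyperplane $(\lambda+\rho)(h_i)=n$, the original wall is real. ∎

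*Proof of Theorem 3.2.* Let $(\beta,Z)$ be an imaginary wall. By $W$-invariance we may assume that $\beta=\sum_i\beta_i\alpha_i$ has minimal height in its orbit. Then $\beta(h_i)\leqslant0$ for all $i$.

In Steps 1–4 we suppose that some $\lambda\in Z$ has $\operatorname{Re}(\lambda+\rho)\in C$, and derive a contradiction. Step 5 passes from $C$ to $X$.

**Step 1: affine support.** Suppose $\beta(h_i)=0$ for all $i\in\operatorname{supp}\beta$. Each component of the support is then affine, and so symmetrizable [Kac, Corollary 4.3 and Lemma 4.6]. The Casimir operator of the corresponding subalgebra gives
$$\sum_id_i\beta_i(\lambda+\rho)(h_i)=0$$
with all $d_i>0$. This is impossible, as the real part is positive. So we may assume $\sum_i\beta_i\beta(h_i)<0$.

**Step 2: a generic point.** The points of $Z$ with $\operatorname{Re}(\lambda+\rho)\in C$ form a nonempty subset that is open in the classical topology, hence Zariski dense. Choose $\lambda$ in it so that, for each $0<\beta'\leqslant\beta$, we have $\lambda+\beta\in Z_{\beta'}$ only if $Z+\beta\subset Z_{\beta'}$. By Proposition 3.1 and Corollary 4.6(3),

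$$0<\beta'\leqslant\beta\ \text{ and }\ \lambda+\beta\in Z_{\beta'}\quad\Longrightarrow\quad W\beta'\subset Q^+. \tag{5.1}$$

**Step 3: adding a node.** We enlarge the diagram, a device familiar from quiver theory [CB]. Adjoin a node $0$ with
$$a_{0i}=a_{i0}=\beta(h_i),\qquad i\in I.$$
This gives a generalized Cartan matrix. Let $\mathfrak g'$ be its Kac–Moody algebra, with Weyl vector again written $\rho$. The $e_i$ and the $f_i$ with $i\in I$ generate copies of $\mathfrak n^+$ and $\mathfrak n^-$ in $\mathfrak g'$, by [Kac, Lemma 1.5]. By Step 1, $\beta(h_0)<0$.

Choose a weight $\Lambda$ of $\mathfrak g'$ with $\Lambda(h_0)=0$ and $\Lambda(h_i)=(\lambda+\beta)(h_i)$ for $i\in I$. In its Verma module, $f_0v_\Lambda$ is singular, and its weight agrees with $\lambda$ on the $h_i$, $i\in I$. So for $0\neq u\in\operatorname{Sing}_\beta(\lambda)$, the vector $m=uf_0v_\Lambda$ is nonzero and singular for $\mathfrak g'$.

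Let $\mathfrak m$ be the sum of the root spaces $\mathfrak g'_{-\delta}$ in which $\alpha_0$ has coefficient one in $\delta$. Choose a basis $\{b\}$ of root vectors of $\mathfrak m$, with dual basis $\{b^\vee\}$. Put $M=U(\mathfrak n^-)v_\Lambda$; as an $\mathfrak n^+$-module this is $M(\lambda+\beta)$. By PBW, multiplication embeds $\mathfrak m\otimes M$ in the Verma module, compatibly with $\mathfrak n^+$. We can write uniquely
$$m=\sum_bb\,m_b,\qquad m_b\in M.$$

Let $\Lambda-\beta'$ be maximal among the weights of the nonzero $m_b$. Then $0\leqslant\beta'\leqslant\beta$. The $m_b$ of this weight are killed by $\mathfrak n^+$, so $W\beta'\subset Q^+$ by (5.1), trivially if $\beta'=0$.

Choose a linear form $\varphi$ on $M$, supported on this weight space, such that
$$f=\sum_b\varphi(m_b)\,b\neq0.$$
Then $f\in\mathfrak g'_{-\gamma}$, where $\gamma=\alpha_0+\beta-\beta'$. Put $H=[f^*,f]$.

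**Step 4: a linear relation.** For $e\in\mathfrak n^+$, applying $b^\vee\otimes\varphi$ to $em=0$ gives

$$\varphi(em_b)=b^\vee([f,e]). \tag{5.2}$$

Since $f^*M=0$, we also have $0=f^*m=\sum_b[f^*,b]\,m_b$. Apply $\varphi$, and sort the terms by the weight $-\delta$ of $b$.

- The terms with $\delta=\gamma$ add up to $(\Lambda-\beta')(H)$.
- If $\delta<\gamma$, then $[f^*,b]\in\mathfrak n^+$. By (5.2), the terms for this $\delta$ add up to the trace $t_\delta$ of Lemma 4.3.
- If $\delta>\gamma$, then $m_b=0$ by the choice of $\beta'$.
- If $\delta$ and $\gamma$ are incomparable, then $[f^*,b]=0$.

Therefore
$$(\Lambda-\beta')(H)+\sum_{\alpha_0\leqslant\delta<\gamma}t_\delta=0.$$
For $0<\delta<\gamma$, exactly one of $\delta$ and $\gamma-\delta$ involves $\alpha_0$. By Lemma 4.3, twice the real part of the last sum is thus $(2\rho-\gamma)(H)$. Taking real parts, we obtain

$$\chi(H)=\beta'(H),\qquad\text{where }\chi=2\operatorname{Re}(\Lambda+\rho)-\alpha_0-\beta. \tag{5.3}$$

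Now $\chi(h_i)=2\operatorname{Re}(\lambda+\rho)(h_i)>0$ for $i\in I$, and $\chi(h_0)=-\beta(h_0)>0$. Proposition 4.1, applied to $\mathfrak g'$, gives $\chi(H)>0$.

On the other hand, choose $w\in W$ with $w\beta'$ of minimal height. Then $w\beta'$ is nonpositive on the $h_i$, $i\in I$. It is also nonpositive on $h_0$, since $w\beta'\in Q^+$. The root $w\gamma$ involves $\alpha_0$ with coefficient one, so it is positive. By (4.2), $\beta'(H)=(w\beta')(wH)\leqslant0$. This contradicts (5.3).

**Step 5: from the chamber to the cone.** We use Gårding's argument for hyperbolic polynomials [Gå]. Let $p$, of degree $n$, define $Z+\rho$. We have shown that $p(\xi)\neq0$ when $\operatorname{Re}\xi\in C$.

Let $\operatorname{Re}\xi\in X$. Write $\operatorname{Re}\xi=t_0\rho+\zeta$ with $t_0>0$ and $\zeta\in X$. For $t>0$ put
$$q_t(s)=p(\sqrt{-1}\operatorname{Im}\xi+t\rho+s\zeta).$$
Its leading coefficient is $p_{\rm top}(\zeta)$, which is nonzero by Corollary 4.6(3). It has no root on the imaginary axis. So the number of its roots with $\operatorname{Re}s>0$ is independent of $t$.

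As $t\to\infty$, the polynomial $t^{-n}q_t(ts)$ tends to $p_{\rm top}(\rho+s\zeta)$. This has no root with $\operatorname{Re}s\geqslant0$, by Corollary 4.6(3) and the convexity of $X$. The number in question is therefore zero, and $p(\xi)=q_{t_0}(1)\neq0$. ∎

## 6. From walls to multiplicities

We follow Fiebig's strategy [F2] of identifying deformed projective modules with Braden–MacPherson sheaves. His results assume symmetrizability, so we give a direct argument. It uses Whittaker coinvariants as the structure functor, an idea that goes back in finite type to Backelin [Ba].

### Deformed projective modules

Fix a noncritical $\lambda$. By Proposition 3.1, every $\nu\preceq\lambda$ is noncritical. Let $R$ be the completion of $S(\mathfrak h)$ at $0$, and $K$ its fraction field. We work with $\mathfrak g\otimes R$-modules $N=\bigoplus_{\eta\leqslant\lambda}N_\eta$ in which $h\in\mathfrak h$ acts on $N_\eta$ by $\eta(h)+h\in R$.

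For an $R$-algebra $B$, write $M_B(\nu)$ and $\nabla_B(\nu)$ for the Verma and dual Verma modules. Maps $N\to\nabla_B(\nu)$ correspond to $R$-linear maps $(N/\mathfrak n^-N)_\nu\to B$. Since Verma modules are free over $U(\mathfrak n^-)\otimes R$, it follows that $\operatorname{Ext}^1(M_R(\eta),\nabla_B(\nu))=0$. By Corollary 4.6(1), $M_K(\nu)=\nabla_K(\nu)$ is simple.

For $\mu\leqslant\lambda$ we recall the usual construction of projectives [RW], which needs no invariant form. The functor $N\mapsto N_\mu$ is represented by the module induced from $U(\mathfrak n^+)\otimes R$, generated in weight $\mu$ and truncated to weights $\leqslant\lambda$. This module is projective and has a finite Verma flag. As $R$ is complete local, it has a summand $P=P(\mu)$ whose unique simple quotient is $L(\mu)$. This summand also has a Verma flag.

The $R$-module $\operatorname{Hom}(P,M_R(\nu))$ is a summand of $M_R(\nu)_\mu$. So it is free and compatible with base change. Computing its rank over $K$ and over $\mathbb C$ gives

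$$(P:M_R(\nu))=\operatorname{rank}\operatorname{Hom}(P,M_R(\nu))=[M(\nu):L(\mu)]. \tag{6.1}$$

**Lemma 6.2.** *Let $\nu\preceq\lambda$ and $\eta\leqslant\lambda$. Let $B$ be $R$ or its localization at a height one prime. Then $\operatorname{Ext}^1(M_B(\eta),M_B(\nu))=0$ unless $\eta\prec\nu$ is an edge whose label $\alpha^\vee$ is a nonunit of $B$. In that case it is killed by $\alpha^\vee$.*

*For each edge $\eta\prec\nu$, there is a singular vector of weight $\eta$ with $\psi=1$ in the Verma module of highest weight $\nu$ over the fraction field of $R/\alpha^\vee$.*

*Proof.* For $\eta=\nu$, any extension splits by lifting the generator. Otherwise, the sequence $0\to B\to K\to K/B\to0$ identifies the Ext group with the singular vectors of weight $\eta$ in $M_B(\nu)\otimes K/B$. Also $K/B$ embeds in $\bigoplus_{\mathfrak p}K/R_{\mathfrak p}$, summed over the height one primes of $B$.

Suppose there is a nonzero singular vector at $\mathfrak p$. Multiplying by a power of a uniformizer gives one over the residue field. So the minors defining $Z_{\nu-\eta}$, expanded at $\nu$, lie in $\mathfrak p\cap S(\mathfrak h)$. This prime is nonzero, and by flatness it has height one. It therefore defines a wall through $\nu$, which must be real. Thus $\eta=\nu-n\alpha$ with $n=(\nu+\rho)(\alpha^\vee)>0$, and $\mathfrak p=(\alpha^\vee)$.

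For such an edge, carry $\alpha$ to a simple root $\alpha_j$ by simple reflections, through positive roots. At each step the element $a$ of Lemma 4.4 is a constant plus a coroot not proportional to $\alpha^\vee$. So Lemma 4.4(1) applies over every $R_{\mathfrak p}/\mathfrak p^k$. It identifies our singular vectors, preserving $\psi$, with the vectors $cf_j^n$ satisfying $\alpha^\vee c=0$. Both remaining claims follow. ∎

Let $\mathcal U\subset\{\nu\preceq\lambda\}$ be closed downwards under $\preceq$. By Lemma 6.2, we can reorder the flag of $P$ to obtain a quotient $P_{\mathcal U}$ whose flag consists of exactly the terms indexed by $\mathcal U$. This quotient is canonical: it is the image of $P$ in the corresponding isotypic summands of $P\otimes K$. For $\nu\in\mathcal U$, every map from $P$ to $M_R(\nu)$ or $\nabla_R(\nu)$ factors through $P_{\mathcal U}$.

*Proof of Theorem 3.3.* Take $\mathcal U=\{\nu\preceq\lambda\}$. If $[M(\lambda):L(\mu)]\neq0$, then $P_{\mathcal U}\neq0$ by (6.1). So $P$ maps onto some $M_R(\nu)$ with $\nu\preceq\lambda$. Its only simple quotient is $L(\mu)$, whence $\mu=\nu$. ∎

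From now on $\lambda$ is also dominant, with $W_0$ finite. Then $\{\nu\preceq\lambda\}=W_\lambda\cdot\lambda$. This set with its edges is the Bruhat graph of $W_\lambda/W_0$, and $\preceq$ is the reverse of the Bruhat order.

**Lemma 6.3.** *If $\nu\preceq\lambda$ and $uv_\nu\in M(\nu)$ is a nonzero singular weight vector, then $\psi(u)\neq0$.*

*Proof.* Let $\eta$ be its weight, and let $D(\eta)$ be the set of positive real coroots on which $\eta+\rho$ is a negative integer. By Theorem 3.3, $\eta\in W_\lambda\cdot\lambda$, so $D(\eta)$ is finite. We prove the claim for all noncritical $\nu$ and all $\eta$ with $D(\eta)$ finite. We induct first on $|D(\eta)|$, and then on the least height of an element $\alpha^\vee\in D(\eta)$.

If $D(\eta)$ is empty, Theorem 3.3 forces $\eta=\nu$, so $u$ is a scalar. If $\alpha^\vee=h_i$ is simple, apply Lemma 4.4(2), which decreases $|D(\eta)|$.

Otherwise choose $i$ with $s_i\alpha^\vee=\alpha^\vee-kh_i$ and $k>0$. If $(\eta+\rho)(h_i)$ were an integer, then $h_i$ or $s_i\alpha^\vee$ would lie in $D(\eta)$, contradicting minimality. So Lemma 4.4(1) applies. It replaces $D(\eta)$ by $s_iD(\eta)$, which lowers the least height. ∎

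### The sheaf attached to a projective module

Fix $\mu=y\cdot\lambda$ with $y\in W_\lambda^{\max}$, and let $\mathcal G$ be the finite graph on $\{\nu:\mu\preceq\nu\preceq\lambda\}$.

We consider sheaves on $\mathcal G$ of the following kind. There is a module $\mathcal B^\nu$ at each vertex, and a map $r_E:\mathcal B^\nu\to\mathcal B^\eta/\alpha^\vee$ for each edge $E:\eta\prec\nu$ with label $\alpha^\vee$. The sections $\Gamma(\mathcal U)$ over a set of vertices are the families $(g_\nu)$ with $r_E(g_\nu)=g_\eta\bmod\alpha^\vee$ along all edges in $\mathcal U$. Put
$$\mathcal B^{\partial\nu}=\operatorname{im}\Big(\Gamma(\{\eta\prec\nu\})\to\bigoplus_{E:\eta\prec\nu}\mathcal B^\eta/\alpha^\vee\Big).$$
The *Braden–MacPherson sheaf* [BM, §1.4] is determined recursively by two conditions: $\mathcal B^\mu$ is free of rank one, and for $\nu\neq\mu$ the maps $r_E$ make $\mathcal B^\nu$ a projective cover of $\mathcal B^{\partial\nu}$. By flatness, its version over $R$ is the completion of its graded version over $S(\mathfrak h)$.

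Define $\mathbb V(N)=N/\sum_i(f_i-1)N$. This functor is exact on modules with Verma flags, and $\psi$ identifies $\mathbb V(M_B(\nu))$ with $B$. Set
$$\mathcal B^\nu=\operatorname{Hom}(P,M_R(\nu))^\vee,$$
the $R$-linear dual. Define $\operatorname{ev}_\nu:\mathbb V(P)\to\mathcal B^\nu$ by $\operatorname{ev}_\nu(g)(\phi)=\mathbb V(\phi)(g)$.

**The map $\operatorname{ev}_\nu$ is surjective.** By Nakayama's lemma, it suffices to see that $\mathbb V(\phi)\neq0$ for each nonzero $\phi:P\to M(\nu)$. The image of $\phi$ contains a singular vector, so this follows from Lemma 6.3.

Next let $E:\eta\prec\nu$ be an edge, and put $B=R/\alpha^\vee$. By Lemma 6.3, the map $((e_i)_i,\psi)$ on $M_B(\nu)_\eta$ is injective modulo the maximal ideal, hence split injective. So the singular vector with $\psi=1$ from Lemma 6.2 is defined over $B$. It gives a map $\theta_E:M_B(\eta)\to M_B(\nu)$ with $\mathbb V(\theta_E)=1$.

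Composing with $\theta_E$ and dualizing defines $r_E:\mathcal B^\nu\to\mathcal B^\eta/\alpha^\vee$. We have $r_E\circ\operatorname{ev}_\nu=\operatorname{ev}_\eta\bmod\alpha^\vee$.

**Proposition 6.4.** *For each downward closed $\mathcal U$, evaluation is an isomorphism $\mathbb V(P_{\mathcal U})\cong\Gamma(\mathcal U)$. Moreover, $\mathcal B$ is the Braden–MacPherson sheaf.*

*Proof.* Evaluation is an isomorphism over $K$. Its source is free and its target is torsion-free. It therefore suffices to prove surjectivity at each height one prime $\mathfrak p$.

The edges with label in $\mathfrak p$ are pairwise disjoint, since distinct positive real coroots are not proportional. By Lemma 6.2, $P_{\mathcal U}\otimes R_{\mathfrak p}$ splits into summands indexed by these edges and by the remaining vertices. So does $\Gamma(\mathcal U)\otimes R_{\mathfrak p}$. For a single vertex, surjectivity is that of $\operatorname{ev}_\nu$.

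For an edge $\eta\prec\nu$, the summand is an extension
$$0\to M_{R_{\mathfrak p}}(\nu)^{\oplus a}\to P'\to M_{R_{\mathfrak p}}(\eta)^{\oplus b}\to0.$$
Its class is killed by $\alpha^\vee$, so multiplication by $\alpha^\vee$ on the quotient lifts to $P'$. Hence the image of $\mathbb V(P')$ in $\mathcal B^\nu_{\mathfrak p}\oplus\mathcal B^\eta_{\mathfrak p}$ contains $0\oplus\alpha^\vee\mathcal B^\eta_{\mathfrak p}$. It also projects onto $\mathcal B^\nu_{\mathfrak p}$, so it contains every section. This proves the first claim.

By (6.1), $\mathcal B^\mu$ has rank one. Let $\nu\neq\mu$. The module $\mathbb V(P)$ maps onto both $\mathcal B^\nu$ and $\Gamma(\{\eta\prec\nu\})$. Hence the $r_E$ map $\mathcal B^\nu$ onto exactly $\mathcal B^{\partial\nu}$.

Let $N$ be the kernel of $P_{\{\eta\preceq\nu\}}\to P_{\{\eta\prec\nu\}}$. It is a direct sum of copies of $M_R(\nu)$. By the first claim, we have an exact sequence

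$$0\to\mathbb V(N)\xrightarrow{\ \operatorname{ev}_\nu\ }\mathcal B^\nu\to\mathcal B^{\partial\nu}\to0. \tag{6.5}$$

Suppose the first map were nonzero modulo the maximal ideal. Then some $\phi:P_{\{\eta\preceq\nu\}}\to M_R(\nu)$ would send a highest weight vector of $N$ to a generator. This would make $L(\nu)$ a quotient of $P$, which is impossible. So $\mathcal B^\nu$ is a projective cover of $\mathcal B^{\partial\nu}$. ∎

### Schubert varieties and the three formulae

Take the finitely many simple roots of $\Delta_\lambda$ that occur in $y$. Let $G'$ be a Kac–Moody group whose simple roots have the Cartan integers of the corresponding coroots. Let $Y$ be the Schubert variety of $y$ in the partial flag variety of $G'$ of type $W_0$. Its geometry needs no symmetrizability [Ku, Chapters VII and XII]. In particular, for $x\leqslant y$ in $W_\lambda^{\max}$,
$$\sum_j\dim IH^{2j}(Y)_x\,q^j=P_{x,y}(q),$$
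and the odd stalks vanish.

Let $T$ be the torus with character lattice $\bigoplus_i\mathbb Zh_i$. Sending the simple roots of $G'$ to the chosen coroots makes $T$ act on $Y$. On each Schubert cell, $T$ acts linearly with distinct positive real coroots as weights. These are pairwise nonproportional. So there are finitely many orbits of dimension at most one, and they form the labelled graph $\mathcal G$.

Since $\rho$ is positive on the chosen coroots, the cocharacter $-x\rho$ contracts a neighbourhood of $x$. Likewise $-\rho$ contracts the normal slice $\Sigma$ at $x$, which is the intersection of $Y$ with the opposite cell.

These are the hypotheses of [BM, §1.1]. We use the following results from [BM, Theorems 1.6 and 1.8, §§1.6 and 3.6], the last of which goes back to Bernstein and Lunts [BL]. For $\nu=x\cdot\lambda\neq\mu$, after extending scalars to $R$:

- $\mathcal B^\nu=IH_T^*(\Sigma)$, a free module with fibre $IH^*(Y)_x$;
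- $\mathcal B^{\partial\nu}=IH^*_T(\Sigma\setminus\{x\})$;
- for $T$, and also for a contracting $\mathbb C^\times$, restriction of equivariant intersection cohomology from $\Sigma$ to $\Sigma\setminus\{x\}$ is a projective cover. Its kernel is the compactly supported group of $\Sigma$, which is free.

*Proof of Theorem 3.4.* **Multiplicities.** By (6.1), Proposition 6.4 and the first fact above,
$$[M(x\cdot\lambda):L(y\cdot\lambda)]=\operatorname{rank}\mathcal B^{x\cdot\lambda}=P_{x,y}(1)$$
for $x\leqslant y$ in $W_\lambda^{\max}$. All other multiplicities vanish by Theorem 3.3. Since $P_{x,y}$ depends only on $xW_0$, the formula of Theorem 2.1 follows.

**Characters.** Inverting gives
$$\operatorname{ch}L(y\cdot\lambda)=\sum_{z\geqslant y}(-1)^{\ell(z)-\ell(y)}Q_{y,z}(1)\operatorname{ch}M(z\cdot\lambda).$$
The sum is finite in each weight because $W_0$ is finite. The weight $0$ is noncritical by Theorem 3.2, and $Q_{1,z}=1$. The case $\lambda=0$, $y=1$ therefore gives
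$$\operatorname{ch}M(0)\sum_{w\in W}\det(w)e^{w\cdot0}=1.$$
The formula of Theorem 2.2 follows.

**Jantzen layers.** We use hard Lefschetz, as Soergel and Kübel do in finite type [S2, Kü]. The cases $x=y$ and $x\not\leqslant y$ are clear. Let $x<y$, and put $\nu=x\cdot\lambda$ and $d=\ell(y)-\ell(x)$. Make $D=\mathbb C[[t]]$ an $R$-algebra by $h\mapsto\rho(h)t$.

By definition, $M(\nu)^k$ is the reduction modulo $t$ of the preimage of $t^k\nabla_D(\nu)$ under the canonical map $M_D(\nu)\to\nabla_D(\nu)$. Since $P$ is projective, the multiplicity of $L(\mu)$ in the $k$th layer is the number of elementary divisors $t^k$ of

$$\operatorname{Hom}(P,M_R(\nu))\to\operatorname{Hom}(P,\nabla_R(\nu)) \tag{6.6}$$

after tensoring with $D$.

With $N$ as in (6.5), restriction gives isomorphisms
$$\operatorname{Hom}(P,\nabla_R(\nu))\cong\operatorname{Hom}(N,\nabla_R(\nu))\cong\operatorname{Hom}(N,M_R(\nu))\cong\mathbb V(N)^\vee.$$
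Thus (6.6) is the transpose of the first map in (6.5). Its elementary divisors over $D$ are therefore those of $\mathcal B^{\partial\nu}\otimes_RD$.

By the freeness in the facts above, we may specialize from $T$ to the cocharacter $\rho$. This gives
$$\mathcal B^{\partial\nu}\otimes_RD\cong IH^*\big((\Sigma\setminus\{x\})/\mathbb C^\times\big).$$
The quotient is projective of dimension $d-1$, and $t$ acts by a nonzero multiple of an ample class. The cokernel of $t$ is $IH^*(Y)_x$. Writing $P_{x,y}=\sum_jp_jq^j$, hard Lefschetz gives
$$\mathcal B^{\partial\nu}\otimes_RD\cong\bigoplus_j\big(D/t^{d-2j}\big)^{\oplus p_j}.$$
So $L(\mu)$ occurs $p_j$ times in layer $d-2j$, and in no other layers. This is the formula of Theorem 2.3. ∎
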